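\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\begin{document}
\title[Generic asymptotic stability of ground states]{On generic asymptotic stability in energy space of ground states for nonlinear Schr\"odinger equations}
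\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $iu_t+\Delta u+\beta(|u|^2)u=0$ in $\R^d$, $d\ge3$, with a generic smooth $\beta$, we prove that every ground state, with at most countably many exceptions, is either linearly unstable or asymptotically stable in $H^1$. No symmetry of the data, no spectral hypothesis and no Fermi Golden Rule (FGR) is assumed. The main step is a proof that (FGR) is generic, at every order and for any number of radial or nonradial internal modes.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long time behavior, near standing waves, of solutions of
\begin{equation}\label{NLS}
iu_t+\Delta u+\beta(|u|^2)u=0,\qquad u(0)=u_0\in H^1(\R^d),\qquad d\ge3.\tag{NLS}
\end{equation}
By a \emph{ground state} we mean a pair $(\omega,\phi)$, where $\omega>0$ and $\phi\in H^1$ is a positive radial solution of $\Delta\phi-\omega\phi+\beta(\phi^2)\phi=0$.

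The linearization at a ground state may have nonzero eigenvalues, called internal modes. They are damped by radiation if a nondegeneracy condition, the Fermi Golden Rule (FGR), holds \cite{Si,BP,SW,GS}. Combining this mechanism with the method of \cite{GNT}, Cuccagna and Mizumachi \cite{CMi} proved asymptotic stability in $H^1$ for even data and one simple internal mode, and for several modes under a sign condition. The sign condition was removed in \cite{Cu1}. For $d=3$ the symmetry assumption was removed by Cuccagna \cite{Cu2} and Bambusi \cite{Ba}, and a simpler proof was found by Cuccagna and Maeda \cite{CM2}. All these theorems assume (FGR), nonresonance conditions, and the absence of embedded eigenvalues and threshold resonances.

That (FGR) is generic was conjectured in \cite{GS,CMi}, and is recorded as unproved in the survey \cite{CM1}. It is known for the vacuum of the Klein--Gordon equation \cite{BC}, where the linearization does not depend on the nonlinearity, and for a point interaction model \cite{KKS}. It has also been checked at low order for some equations on the line \cite{Ma,Ri,CM3}. Embedded eigenvalues were recently excluded for pure powers by Kim \cite{Ki}. In \cite{CPV} they are removed by perturbing the linear operator. The difficulty for \eqref{NLS} is that only $\beta$ can be varied, and that it determines at once the ground state, the modes and the radiation.

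In the present paper we prove that all these assumptions are generic. The only hypotheses of our main theorem are the following.
\begin{itemize}
\item[(H1)] $\beta\in C^\infty([0,\infty),\R)$ and $\beta(0)=0$.
\item[(H2)] For some $p\in(1,\frac{d+2}{d-2})$, $|\beta(v^2)|+v^2|\beta'(v^2)|\lesssim v^{p-1}$ when $v\ge1$.
\end{itemize}
Fix $\beta_0$ satisfying (H1)--(H2). Let $\cB$ be a separable Fr\'echet space of functions satisfying (H1)--(H2), continuously embedded in $C^\infty([0,\infty))$, whose closure there contains $C_0^\infty(0,\infty)$. One example is the space of Schwartz functions on $[0,\infty)$ vanishing at $0$. Another is the space of entire functions $\sum_{k\ge1}c_ks^ke^{-s}/k!$ with $c\in\ell^1$. \emph{Generic} means: for all $\beta\in\beta_0+\cB$ outside a meagre set. We denote by $H$ the linearized operator, see \eqref{H}.

\begin{theorem}\label{main}
Let $d\ge3$. For generic $\beta$, all but countably many ground states $(\omega_0,\phi)$ satisfy one of the following alternatives.
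\begin{itemize}
\item[(i)] $H$ has a nonreal eigenvalue, that is, $\phi$ is linearly unstable.
\item[(ii)] $\phi$ lies on a smooth branch $\phi_\omega$ and is orbitally stable, and there are $\ve_0,C>0$ with the following property. If
$$\ve:=\inf_{\theta,y}\|u_0-e^{i\theta}\phi(\cdot-y)\|_{H^1}<\ve_0,$$
then there exist $\omega_+>0$, $v_+\in\R^d$, $h_+\in H^1$ and $C^1$ functions $\theta(t),y(t)$ such that $|\omega_+-\omega_0|+|v_+|+\|h_+\|_{H^1}\le C\ve$ and
$$\lim_{t\to\infty}\big\|u(t)-e^{i\theta(t)+iv_+\cdot x/2}\phi_{\omega_+}(\cdot-y(t))-e^{it\Delta}h_+\big\|_{H^1}=0.$$
\end{itemize}
Alternative (ii) holds for all but countably many of the ground states that locally minimize the energy at fixed mass.
\end{theorem}

\begin{remark}
If in addition $|\pd_v^2\beta(v^2)|\lesssim v^{p-3}$ for $v\ge1$, then (i) implies orbital instability by \cite{GO}. For generic such $\beta$, orbital and asymptotic stability are therefore equivalent, up to countably many ground states.
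\end{remark}
\begin{remark}
The theorem says nothing about a prescribed nonlinearity, nor about the exceptional ground states.
\end{remark}

To describe the proof, let $L_+=-\Delta+\omega-\beta(\phi^2)-2\beta'(\phi^2)\phi^2$ and consider the following properties of a ground state. A function is called \emph{fast} if it is $O(e^{-\gamma|x|})$ for every $\gamma<\sqrt\omega$.
\begin{itemize}
\item[(H3)] $L_+$ has no radial kernel, and $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2\ne0$ along the resulting branch.
\item[(H4)] $L_+$ has exactly one negative eigenvalue, and $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2>0$.
\item[(H5)] $H$ has no fast eigenfunction with a positive eigenvalue.
\item[(H6)] $HW=\omega W$ has no nonzero solution tending to $0$ at infinity.
\item[(H7)] The eigenspaces of the distinct positive eigenvalues $\lambda_1,\dots,\lambda_N$ are irreducible under rotations, and $\omega,\lambda_1,\dots,\lambda_N$ are linearly independent over $\mathbb Q$.
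\item[(H8)] (FGR) holds in the form of Hypothesis \ref{FGR}.
\end{itemize}

\begin{theorem}\label{cond}
Assume (H1)--(H8). Then (ii) holds.
\end{theorem}
\begin{theorem}\label{gen}
For generic $\beta$, all but countably many ground states satisfy (H3), and all but countably many of those satisfying (H3)--(H4) satisfy (H5)--(H8).
\end{theorem}

Theorem \ref{gen} is the main new step. We perturb $\beta$ near $s=0$, so that the perturbation acts only in the far tail of $\phi$. There the internal modes are exponentially larger than $\phi$, and by convexity a single term dominates the variation of each (FGR) coefficient.

\begin{remark}
Theorem \ref{cond} is a variant of the results of \cite{Cu2,Ba,CM2}. Its proof uses the refined profiles and the energy argument of \cite{CM2}, and a linear estimate based on an idea of Beceanu \cite{Be}. We cannot simply quote \cite{CM2}, even for $d=3$. Its (FGR) is a linear independence condition, which nonradial modes can violate for every choice of the coefficients. For instance, a mode of angular momentum $2$ resonating at third order has $35$ cubic monomials, while the even spherical harmonics of degree at most $6$ span only $28$ dimensions. Hypothesis \ref{FGR} asks only that one number be nonzero for each resonant frequency.
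\end{remark}

Section 2 contains the linear theory and Section 3 the normal form. Theorem \ref{cond} is proved in Section 4, and Theorems \ref{gen} and \ref{main} in Section 5. A transversality lemma is proved in the Appendix.

We end with some notation. We set $r=|x|$, $f(u)=\beta(|u|^2)u$, $D=s\frac d{ds}$, $\kappa_0=\sqrt\omega$, $q=\frac{2d}{d-2}$ and $\vec u={}^t(u,\bar u)$. The matrices $\sigma_1,\sigma_3$ are the Pauli matrices. The Hermitian product $(\cdot,\cdot)$ of $L^2$ is linear in the first slot, and $\la\cdot,\cdot\ra$ is its real part. Functions of $r$ are integrated against $r^{d-1}dr$. We write $\tO(e^{cr})$ for a quantity that is $O(e^{(c+\delta)r})$ as $r\to\infty$ for every $\delta>0$.

\section{Linearization and set up}
A ground state is smooth and satisfies $\phi'<0$ for $r>0$ \cite{GNN}. By ODE uniqueness $\phi''(0)<0$. Also $\phi\sim cr^{-(d-1)/2}e^{-\kappa_0r}$ and $\phi'/\phi\to-\kappa_0$. Put
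\begin{equation}\label{H}
Q_\beta=\begin{pmatrix}\beta+D\beta&D\beta\\ D\beta&\beta+D\beta\end{pmatrix}(\phi^2),\qquad \cL=-\Delta+\omega-Q_\beta,\qquad H=\sigma_3\cL,
\end{equation}
and $H_0=\sigma_3(-\Delta+\omega)$. Then $\sigma_1H\sigma_1=-H$ and $Q_\beta=\tO(e^{-2\kappa_0r})$.

We use the following classical consequences of (H3)--(H4) \cite{W1,W2,GSS,CGNT}. The spectrum of $H$ is real, with essential part $\R\setminus(-\omega,\omega)$. The generalized kernel $N_g$ is spanned by the vectors $\vec u$ with $u=i\phi,\pd_\omega\phi,\pd_j\phi,ix_j\phi$. The form $(\cL\cdot,\cdot)$ is positive definite on $(\sigma_3N_g)^\perp$. Hence positive eigenvalues are semisimple and their eigenfunctions satisfy
\begin{equation}\label{krein}(\xi,\sigma_3\xi)>0.\end{equation}
Finally, for small $\ve$ the solution is global and remains at distance $O(\ve)$ in $H^1$ from the orbit of $\phi$ under phase rotations and translations.

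Let $\mathcal H_\ell$ be the complex spherical harmonics of degree $\ell$. On functions $W(r)Y$, $Y\in\mathcal H_\ell$, the operator $\cL-\tau\sigma_3$ acts as a real symmetric ordinary differential operator $T=T_{\ell,\tau}$. Let $X^k_\gamma$ be the space of real $W=(W_+,W_-)$ with $e^{\gamma\la x\ra}WY\in H^k$. For $\tau>0$ put
$$\kappa=\sqrt{\omega-\tau}\in[0,\kappa_0)\cup i(0,\infty),\qquad\kappa'=\sqrt{\omega+\tau}.$$
A \emph{free solution} is a solution of $(-\Delta_\ell+\kappa^2)h=0$ on $(0,\infty)$, where $\Delta_\ell$ is the Laplacian in this sector. For $\kappa>0$ the decaying one is $K_{\ell,\kappa}=r^{1-d/2}K_{\ell+d/2-1}(\kappa r)$.

\begin{lemma}\label{ode}
Let $\tau>0$ and $\Re\kappa<\gamma<\kappa_0$.
\begin{itemize}
\item[(a)] $T:X^2_\gamma\to X^0_\gamma$ is Fredholm of index $-1$. Its range is the annihilator of $\mathcal E=\{e\in X^2_{-\gamma}:Te=0\}$.
\item[(b)] Let $W\in X^2_{-\gamma}$ and $TW=\tO(e^{-\gamma_1r})$ with $\Re\kappa<\gamma_1\le\kappa_0$. Then $W=(h,0)+\tO(e^{-\gamma_1r})$ for a unique free solution $h$, called the \emph{tail} of $W$. This expansion can be differentiated once.
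\item[(c)] The kernel of $T$ in $X^2_\gamma$ has dimension at most one. A nonzero element has the form $\xi=(0,cK_{\ell,\kappa'})+\tO(e^{-(\kappa'+2\kappa_0)r})$ with $c\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
We use variation of constants with Bessel functions. Since $\gamma<\kappa'$, the operator $-\Delta_\ell+\kappa'^2$ is an isomorphism $X^2_{\pm\gamma}\to X^0_{\pm\gamma}$. Since $\gamma>\Re\kappa$, the operator $-\Delta_\ell+\kappa^2$ is injective on $X^2_\gamma$. Its inverse is obtained by integrating from infinity, and the result is regular at $0$ exactly when the source is orthogonal to the regular free solution. As $Q_\beta$ is compact and $T$ is symmetric, (a) follows.

In (b), $Q_\beta W$ is fast. We integrate the first equation from infinity and apply the above isomorphism to the second.

In (c), iterating these integrations gives $\xi=\tO(e^{-\kappa'r})$. Integrating both equations from infinity, we then get
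$$\xi(r)=(0,cK_{\ell,\kappa'})+\int_r^\infty\mathcal G(r,s)Q_\beta\xi(s)\,ds,\qquad|\mathcal G(r,s)|\lesssim s^Ce^{\kappa'(s-r)},$$
for $r\ge1$. This gives the expansion. If $c=0$, Gronwall's inequality gives $\xi=0$.
\end{proof}

Thus (H5) says that every $T_{\ell,\tau}$ is injective on $X^2_\gamma$. In that case $\mathcal E$ is spanned by one real function $e_{\ell,\tau}$, whose tail is nonzero. It follows that $H$ has no eigenvalue in $(\omega,\infty)$, and that each eigenvalue in $(0,\omega)$ is simple in each sector. Given (H5), hypothesis (H6) says that the tail of $e_{\ell,\omega}$ is never a multiple of $r^{2-d-\ell}$.

Let $\rho=e^{-\gamma\la x\ra}$, with $\gamma>0$ small. Let $P$ be the Riesz projection on the spectrum of $H$ in $(-\omega,\omega)$, and set
$$\widetilde H=H(1-P)-iP,\qquad\widetilde R(\zeta)=(\widetilde H-\zeta)^{-1}.$$

\begin{lemma}\label{lap}
Assume (H3)--(H6). Then $P$ has finite rank, and $\rho\widetilde R(\zeta)\rho$ extends to a bounded, norm continuous function on $\Im\zeta\ge0$. Let $\tau>\omega$, and let $G$ be smooth and exponentially decaying, with finitely many harmonics and $PG=0$. Then
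$$\Im(\widetilde R(\tau+i0)G,\sigma_3G)\ge0.$$
The inequality is strict if $(\sigma_3G,e_{\ell,\tau}Y)\ne0$ for some $\ell$ and $Y\in\mathcal H_\ell$.
\end{lemma}
\begin{proof}
For $t\neq0$, $\rho e^{-itH_0}\rho$ is compact, with norm $O(\la t\ra^{-d/2})$. So $\rho(H_0-\zeta)^{-1}\rho$ is compact, continuous on $\Im\zeta\ge0$, and vanishes at infinity. By the Fredholm alternative and the symmetry $W\mapsto\sigma_1\overline W$, it suffices to exclude nonzero solutions $W\in\rho^{-1}L^2$ of
$$W=(H_0-\tau-i0)^{-1}\sigma_3Q_\beta W,\qquad\tau\ge\omega.$$
Each harmonic component of such a $W$ is a complex multiple of $e_{\ell,\tau}$. Its tail is an outgoing Hankel function if $\tau>\omega$, and a multiple of $r^{2-d-\ell}$ if $\tau=\omega$. The tail of $e_{\ell,\tau}$ is real and nonzero, and (H6) holds, so $W=0$. Hence the weighted resolvent of $H$ is continuous up to a real neighborhood of the essential spectrum and is bounded at infinity. In particular eigenvalues do not accumulate at $\pm\omega$, and the first assertion follows.

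For the second, let $W=\widetilde R(\tau+i0)G$ and $k=\sqrt{\tau-\omega}$. In an orthonormal basis of harmonics, the components of $W$ have tails asymptotic to $c_\nu r^{-(d-1)/2}e^{ikr}$. Green's formula gives $\Im(W,\sigma_3G)=k\sum|c_\nu|^2$. If this vanishes, $W$ decays exponentially, and then $(\sigma_3G,eY)=(W,(Te)Y)=0$.
\end{proof}

Let $\mathcal K$ be the Fourier multiplier in time which acts on the component $e^{-i\tau t}$ by $-\widetilde R(\tau+i0)$. It is causal by the Paley--Wiener theorem. Below, time norms are taken on $I=[0,t_1]$, and all bounds are uniform in $t_1$.

\begin{lemma}\label{str}
Assume (H3)--(H6). Let $\alpha=(\alpha_0,\alpha'):I\to\R\times\R^d$ be small in $L^\infty$, and let $w\in C(I;H^1)$ solve
$$iw_t=(\widetilde H+\alpha_0\sigma_3+i\alpha'\cdot\nabla)w+G+E.$$
Then, with $G$ extended by zero and $o(1)\to0$ as $\|\alpha\|_{L^\infty}\to0$,
\begin{align}
\|w\|_{L^2W^{1,q}}&\lesssim\|w(0)\|_{H^1}+\|G+E\|_{L^2W^{1,q'}},\label{s1}\\
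\|\rho(w-\mathcal KG)\|_{L^2L^2}&\lesssim\|w(0)\|_{L^2}+\|E\|_{L^2L^{q'}}+o(1)\|\rho^{-1}G\|_{L^2L^2}.\label{s2}
\end{align}
\end{lemma}
\begin{proof}
The propagator $U_\alpha(t,s)$ of $H_0+\alpha_0\sigma_3+i\alpha'\cdot\nabla$ is the free one composed with phases and translations. So it satisfies the dispersive estimate and the endpoint Strichartz estimates \cite{KT}, uniformly in $\alpha$. Write $\widetilde H=H_0+\rho B\rho$ with $B$ bounded, and put
$$A_\alpha g=-i\int_0^t\rho U_\alpha(t,s)\rho\,g(s)\,ds.$$
The norm of $\rho(U_\alpha-U_0)(s+\sigma,s)\rho$ is $O(\la\sigma\ra^{-d/2})$. For fixed $\sigma>0$ it tends to $0$ with $\|\alpha\|_{L^\infty}$, uniformly in $s$, because the free kernel is bounded and continuous. By dominated convergence and Young's inequality, $A_\alpha\to A_0$ in norm on $L^2L^2$.

By the resolvent identity, $1-A_0B$ has a causal inverse with symbol $1-\rho\widetilde R(\tau+i0)\rho B$, which is bounded by Lemma \ref{lap}. Moreover $(1-A_0B)^{-1}A_0=\rho\mathcal K\rho$. Duhamel's formula reads
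$$(1-A_\alpha B)\rho w=A_\alpha\rho^{-1}G+w_1,\qquad\|w_1\|_{L^2L^2}\lesssim\|w(0)\|_{L^2}+\|E\|_{L^2L^{q'}}.$$
Inverting gives \eqref{s2}. The case $G=0$ of \eqref{s2} bounds $\rho w$, and then \cite{KT} gives \eqref{s1} without derivatives. Finally $\nabla w$ solves an equation of the same form with the extra source $[\nabla,\rho B\rho]w$, which is controlled by $\rho w$.
\end{proof}

\section{Normal form expansions}
In this section we assume (H3)--(H7). The eigenspace of $\lambda_j$ is $\xi_j(r)\mathcal H_{\ell_j}$, with $\xi_j$ real and $\la\xi_j,\sigma_3\xi_j\ra=1$. We order $\Z_{\ge0}^N$ componentwise and denote its unit vectors by $1_j$. Let $\bN=\{a:a\cdot\lambda<\omega\}$, and let $\bM$ be the finite set of minimal elements of its complement. If $m\in\bM$, then $|m|\ge2$ and $m\cdot\lambda>\omega$. For $a\neq0$ we write
$$\ell(a)=\sum a_j\ell_j,\quad\kappa_a=\sqrt{\omega-a\cdot\lambda},\quad T_a=T_{\ell(a),a\cdot\lambda},\quad e_a=e_{\ell(a),a\cdot\lambda}.$$

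We define functions $W_a=(U_a,V_a)$ of $r$ recursively, starting from $W_0=(\phi,\phi)$ and $W_{1_j}=\xi_j$. For $a\in\bN\cup\bM$ with $|a|\ge2$, let $F_a$ be the coefficient of $z^a$ in the formal Taylor expansion of
\begin{equation}\label{rec}
\beta(UV)\,(U,V),\qquad\text{where }(U,V)=\sum_{a'<a}z^{a'}W_{a'}.
\end{equation}
If $a\in\bN$, then $a\cdot\lambda$ is not in the spectrum by (H7), and we let $W_a$ be the $L^2$ solution of $T_aW_a=F_a$. The function $F_a$ belongs to the sector $\ell(a)$, because the harmonics $((x_1+ix_2)/r)^\ell$ are closed under multiplication.

Since $\beta(0)=0$, every term of $F_a$ contains a factor $V_{a'}$. By induction and Lemma \ref{ode}(b), $F_a$ and $V_a$ are fast, and
\begin{equation}\label{tails}
U_a=c_aK_{\ell(a),\kappa_a}+\text{fast}\qquad(0\ne a\in\bN).
\end{equation}
Set $\Gamma_a=\la e_a,F_a\ra$. By (H5), $c_{1_j}\ne0$. By Lemma \ref{ode}(a), for $a\in\bN$ with $|a|\ge2$ we have $c_a\ne0$ if and only if $\Gamma_a\ne0$.

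\begin{hypothesis}\label{FGR}
$\Gamma_m\ne0$ for every $m\in\bM$.
\end{hypothesis}

We now construct a refined profile, following \cite{CM2}. Denote the given frequency by $\omega_0$; the symbols $H$, $P$, $\widetilde R$ refer to it. Let $S$ be the action, so that $\nabla S(u)=-\Delta u+\omega_0u-f(u)$. The mode variables are $Z=(Z_j)$, $Z_j\in\mathcal H_{\ell_j}$. Put
$$\mu=\sum_{m\in\bM}\prod_j|Z_j|^{m_j},\qquad\tau_{\pm m}=\pm m\cdot\lambda(\omega_0)\quad(m\in\bM).$$
A polynomial has \emph{type} $(m,n)$ if it is homogeneous of degree $m_j$ in $Z_j$ and of degree $n_j$ in $\bar Z_j$ for each $j$. Remainders are measured in the norms $\|\rho^{-1}\cdot\|_{H^k}$.

\begin{lemma}\label{prof}
Assume (H1)--(H8). Let $\bp=(\theta,y,\omega,v,Z)$, with $(\omega,v,Z)$ near $(\omega_0,0,0)$. There are a smooth family
\begin{gather*}
\Phi(\bp)=e^{i\theta}\Psi(\cdot-y),\qquad\Psi=e^{iv\cdot x/2}\varphi(\omega,Z),\\
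\vec\varphi=\vec\phi_\omega+\sum_j(\xi_jZ_j+\sigma_1\xi_j\bar Z_j)+O(|Z|^2),
\end{gather*}
and a smooth vector field $\cX(\omega,v,Z)$ such that $\cR:=\nabla S(\Phi)-i\,d\Phi\,\cX$ satisfies $\la\cR,d\Phi\,w\ra=0$ for all $w$. If $|\omega-\omega_0|+|v|+|Z|\lesssim\ve$, then $\cX=O(\ve)$, and at $\theta=0$, $y=0$ we have $d\cR=O(\ve)$ and
\begin{gather}
\sigma_3\vec\cR=\sum_{m\in\pm\bM}G_m+O(\ve\mu),\qquad\sigma_3\,d\vec\cR\,\cX=-i\sum_{m\in\pm\bM}\tau_mG_m+O(\ve\mu),\label{R}\\
dG_m\,\cX=-i\tau_mG_m+O(\ve\mu).\label{G}
\end{gather}
For $m\in\bM$, $G_m(Z)$ has type $(m,0)$, $G_{-m}=-\sigma_1\overline{G_m}$, and
\begin{equation}\label{coer}
\Im(\widetilde R(\tau_m+i0)G_m,\sigma_3G_m)\gtrsim\prod_j|Z_j|^{2m_j}.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1.} For $c=(c_\theta,c_y,c_\omega,c_v)$ let
$$\mathcal T_c\varphi=ic_\theta\varphi-c_y\cdot\nabla\varphi+c_\omega\pd_\omega\varphi+\tfrac i2c_v\cdot x\,\varphi.$$
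We look for polynomials $\varphi,c,\mathcal Z$ in $(Z,\bar Z)$, smooth in $\omega$, which make
$$\cR^0=-\Delta\varphi+\omega\varphi-f(\varphi)-i(d_Z\varphi\,\mathcal Z+\mathcal T_c\varphi)$$
small. We require that $c$ contain only types with $m=n\ne0$, and that $\mathcal Z_j+i\lambda_jZ_j$ contain only types with $m-n=1_j$, $n\ne0$. The terms of $\cR^0$ of degree at most one vanish. By induction on the degree we remove the types $(m,n)$ with $m+n\in\bN$, and those with $m+n\in\bM$ and $m,n\ne0$. For all of these $|(m-n)\cdot\lambda|<\omega$.

The part of type $(m,n)$ of $\sigma_3\vec\cR^0$ equals $(H_\omega-(m-n)\cdot\lambda)\varphi_{mn}$, plus terms known from lower degrees, plus the contribution of the new coefficients of $c$ and $\mathcal Z$. This contribution is an arbitrary element of $N_g$ if $m=n$, and of $\ker(H_\omega\mp\lambda_j)$ if $m-n=\pm1_j$. In these cases we use it to cancel the corresponding spectral component, and solve for $\varphi_{mn}$ in the complementary spectral subspace. In all other cases the operator is invertible by (H7). The solution is uniquely determined, so it respects the symmetry $W\mapsto\sigma_1\overline W$. It is smooth in $\omega$ and decays exponentially.

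Let $\cX^0$ be the vector field
\begin{gather*}
\dot y=v+c_y,\qquad\dot\theta=\omega-\omega_0+\tfrac12v\cdot\dot y-\tfrac14|v|^2+c_\theta,\\
\dot\omega=c_\omega,\qquad\dot v=c_v,\qquad\dot Z=\mathcal Z.
\end{gather*}
A direct computation gives $\nabla S(\Phi)-i\,d\Phi\,\cX^0=e^{iv\cdot x/2}\cR^0$ at $\theta=0$, $y=0$.

\emph{Step 2.} Let $\mathcal J$ be the class of finite sums of monomials of types $(m,n)$, $m+n\in\bM$, with coefficients smooth in $(\omega,v,Z)$. Let $\mathcal J_1$ be the subclass where the coefficients vanish at $(\omega_0,0,0)$. Elements of $\mathcal J_1$ are $O(\ve\mu)$. By Taylor's formula, $\sigma_3\vec\cR^0$ is the sum of its terms of types $(m,0)$ and $(0,m)$, $m\in\bM$, and of an element of $\mathcal J_1$. Denote the term of type $(m,0)$ at $\omega_0$ by $-\sigma_3\mathsf F_m(Z)$.

At the base point the range of $d\vec\Phi$ spans the range of $P$, so the form $\la i\,d\Phi\,\cdot,d\Phi\,\cdot\ra$ is nondegenerate nearby. The condition $\la\cR,d\Phi\,\cdot\ra=0$ therefore determines $\cX=\cX^0+\cX^1$, with $\cX^1\in\mathcal J$. At the base point this correction acts on $\sigma_3\vec\cR^0$ as $1-P$. So the first formula in \eqref{R} holds with a remainder in $\mathcal J_1$ and with $G_m=-(1-P)\sigma_3\mathsf F_m$.

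Every nonlinear term of $\mathcal Z_j$ contains a component of $Z_j$ as a factor, and $|m|\geq2$ on $\bM$. Hence $\cX$ maps a monomial of type $(m,n)$, $m+n\in\bM$, to $-i(m-n)\cdot\lambda(\omega_0)$ times itself, up to $O(\ve\mu)$. Also $\cX=O(\ve)$. This gives \eqref{G} and the second formula in \eqref{R}. Since $\cR=O(|Z|^2)$, we have $d\cR=O(\ve)$.

\emph{Step 3.} All terms of $c$, of $\mathcal Z_j+i\lambda_jZ_j$ and of $\overline{\mathcal Z}_j$ vanish when $\bar Z$ is formally set to zero. So the terms of type $(a,0)$ obey the recursion \eqref{rec}, with $\xi_jZ_j$ in place of $\xi_j$ and with $\cL-(a\cdot\lambda)\sigma_3$ in place of $T_a$.

Filter the polynomials on the sphere by degree. The associated graded ring is $\bigoplus_\ell\mathcal H_\ell\cong\C[x]/(|x|^2)$. Let $[Z^a]\in\mathcal H_{\ell(a)}$ be the top component of the pointwise product $\prod Z_j^{a_j}$. By induction, modulo harmonics of degree less than $\ell(a)$,
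$$\varphi_{a0}=W_a[Z^a],\qquad\mathsf F_a=F_a[Z^a].$$
For $d\ge3$ the polynomial $|x|^2$ is irreducible, so the graded ring has no zero divisors. Thus $[Z^m]\ne0$ whenever $Z_j\ne0$ for all $j$ with $m_j>0$.

Each element of the range of $P$ is $H-\tau_m$ applied to an exponentially decaying function, so it is $\sigma_3$-orthogonal to $e_m[Z^m]$. Consequently, for such $Z$,
$$(\sigma_3G_m,e_m[Z^m])=-\Gamma_m\|[Z^m]\|_{L^2(S^{d-1})}^2\ne0.$$
By Lemma \ref{lap} the left side of \eqref{coer} is then positive. Homogeneity in each $Z_j$ and compactness give \eqref{coer}.
\end{proof}

\section{Proof of Theorem \ref{cond}}
By orbital stability and the implicit function theorem, for $t\ge0$ we can write
$$e^{-i\omega_0t}u=\Phi(\bp)+\eta^\sharp,\qquad\la i\eta^\sharp,d\Phi\,\cdot\ra=0,\qquad\eta^\sharp=e^{i\theta}\eta(\cdot-y),$$
with $\bp\in C^1$ and
\begin{equation}\label{orb}
|\omega-\omega_0|+|v|+|Z|+\|\eta\|_{H^1}\lesssim\ve.
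\end{equation}
On $I=[0,t_1]$ let $\mathsf m=\|\mu\|_{L^2}$ and $\mathsf n=\|\eta\|_{L^2W^{1,q}}$. Both are finite by the local theory \cite{Ca,KT}. With $\bq=\dot\bp-\cX$, the equation becomes
\begin{equation}\label{eta}
i\eta^\sharp_t+i\,d\Phi\,\bq=\cR+\nabla^2S(\Phi)\eta^\sharp+\mathcal N,
\end{equation}
where $\mathcal N=f(\Phi)+f'(\Phi)\eta^\sharp-f(\Phi+\eta^\sharp)$. In estimates we remove the phase and the translation from all terms.

\begin{lemma}\label{nl}
We have $\|\mathcal N\|_{W^{1,q'}}\lesssim\ve^{2/d}\|\eta\|_{W^{1,q}}$ and $|\bq|\lesssim\ve\|\eta\|_{L^q}$. Moreover
\begin{equation}\label{en}
\frac d{dt}S(\Phi)=-\la\eta^\sharp,d\cR\,\cX\ra+O(\ve\|\eta\|_{L^q}^2).
\end{equation}
\end{lemma}
\begin{proof}
By (H1)--(H2), $|\mathcal N|+|\nabla\mathcal N|\lesssim\mathfrak a\,(|\eta|+|\nabla\eta|)$, where
$$\mathfrak a=(\rho|\eta|+|\eta|^2)1_{|\eta|\le1}+|\eta|^{4/(d-2)}1_{|\eta|>1}.$$
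By \eqref{orb}, $\|\mathfrak a\|_{L^{d/2}}\lesssim\ve^{2/d}$, and H\"older's inequality gives the first bound. Also $|\mathcal N|\lesssim|\eta|^2+|\eta|^q$, so $|\la\mathcal N,d\Phi\,w\ra|\lesssim|w|\|\eta\|_{L^q}^2$.

Differentiating the definition of $\cR$ gives
$$\nabla^2S(\Phi)\,d\Phi\,w=d\cR\,w+i\,d^2\Phi(\cX,w)+i\,d\Phi\,(d\cX\,w).$$
We pair \eqref{eta} with $d\Phi\,w$ and use this identity, the orthogonality conditions on $\cR$ and $\eta^\sharp$, and the time derivative of the latter. The result is
\begin{equation}\label{mod}
\la i\,d\Phi\,\bq,d\Phi\,w\ra=\la\eta^\sharp,d\cR\,w\ra+\la\mathcal N,d\Phi\,w\ra+\la i\eta^\sharp,d^2\Phi(\bq,w)\ra.
\end{equation}
The form on the left is nondegenerate and $d\cR=O(\ve)$, which gives the bound on $\bq$. Finally,
$$\frac d{dt}S(\Phi)=\la\cR+i\,d\Phi\,\cX,d\Phi(\cX+\bq)\ra=-\la i\,d\Phi\,\bq,d\Phi\,\cX\ra.$$
So \eqref{en} follows from \eqref{mod} with $w=\cX=O(\ve)$.
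\end{proof}

The orthogonality conditions give $P\vec\eta=O(\ve\|\eta\|_{L^q})$, and $\Psi-\phi_{\omega_0}=O(\ve)$. By \eqref{R} and Lemma \ref{nl}, equation \eqref{eta} can therefore be written as
\begin{gather*}
i\vec\eta_t=(\widetilde H+\dot\theta\sigma_3+i\dot y\cdot\nabla)\vec\eta+\sum_{m\in\pm\bM}G_m+E,\\
\|E\|_{L^2W^{1,q'}}\lesssim\ve^{2/d}(\mathsf m+\mathsf n),\qquad|\dot\theta|+|\dot y|\lesssim\ve.
\end{gather*}
Now \eqref{s1} gives
\begin{equation}\label{n}\mathsf n\lesssim\ve+\mathsf m.\end{equation}
From here on $o(1)\to0$ as $\ve\to0$, uniformly in $t_1$.

\begin{lemma}\label{osc}
We have $\vec\eta=-\sum_{m\in\pm\bM}\widetilde R(\tau_m+i0)G_m+g$ with $\|\rho g\|_{L^2L^2}\lesssim\ve+o(1)\mathsf m$.
\end{lemma}
\begin{proof}
By \eqref{s2} and \eqref{n}, it suffices to compare $\mathcal KG_m$ with $-\widetilde R(\tau_m+i0)G_m$. By \eqref{G} and Lemma \ref{nl},
\begin{equation}\label{slow}
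\|\rho^{-1}(\pd_t+i\tau_m)G_m\|_{L^2L^2}\lesssim\ve(\ve+\mathsf m).
\end{equation}
Extend $e^{i\tau_mt}G_m$ continuously to $\R$, linearly on $[-1,0]$ and $[t_1,t_1+1]$ and by zero beyond. The added pieces are $O(\ve^2)$ in $H^1_t(\rho L^2)$. By Lemma \ref{lap}, for each $\delta>0$ and all $\tau\in\R$,
$$\|\rho(\widetilde R(\tau+i0)-\widetilde R(\tau_m+i0))\rho\|\le\delta+C_\delta|\tau-\tau_m|.$$
By Plancherel's theorem the difference in question is $O(\ve^2+\delta\mathsf m+C_\delta\ve(\ve+\mathsf m))$. We let $\delta\to0$ so slowly that $C_\delta\ve\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond}]
By \eqref{R} and \eqref{en},
$$\frac d{dt}S(\Phi)=-\frac12\Re\sum_{m\in\pm\bM}i\tau_m(\vec\eta,\sigma_3G_m)+O\big(\ve(\mu^2+\|\eta\|_{L^q}^2)\big).$$
We insert Lemma \ref{osc} and integrate over $I$. The left side contributes $O(\ve^2)$, since $\phi_{\omega_0}$ is a critical point of $S$. By (H7) the $\tau_m$ are distinct. So an integration by parts and \eqref{slow} show that, for $m\ne m'$,
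$$\int_I(\widetilde R(\tau_{m'}+i0)G_{m'},\sigma_3G_m)\,dt=O\big(\ve^4+\ve\mathsf m(\ve+\mathsf m)\big).$$
The diagonal terms for $m$ and $-m$ are equal, by the symmetry $W\mapsto\sigma_1\overline W$. Hence
$$\sum_{m\in\bM}\tau_m\int_I\Im(\widetilde R(\tau_m+i0)G_m,\sigma_3G_m)\,dt\lesssim\ve^2+\ve\mathsf m+o(1)\mathsf m^2.$$
By \eqref{coer} the left side is $\gtrsim\mathsf m^2$. Thus $\mathsf m+\mathsf n\lesssim\ve$, and we may let $t_1\to\infty$.

The set $\bM$ contains a multiple of each $1_j$, and $\dot Z$ is bounded, so $Z(t)\to0$. By \eqref{eta}, $(i\pd_t+\Delta)(e^{i\omega_0t}\eta^\sharp)\in L^2(0,\infty;W^{1,q'})$. By \cite{KT} there is $h_+$ with $\|h_+\|_{H^1}\lesssim\ve$ and $e^{i\omega_0t}\eta^\sharp-e^{it\Delta}h_+\to0$ in $H^1$. In particular $\eta\to0$ in $L^s$ for $2<s<q$. Conservation of mass and momentum then shows that $\|\phi_{\omega(t)}\|_{L^2}^2$ and $v(t)\|\phi_{\omega(t)}\|^2_{L^2}$ converge. By (H4), $\omega(t)\to\omega_+$ and $v(t)\to v_+$. Together with \eqref{orb} this gives (ii), after renaming the phase.
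\end{proof}

\section{Proofs of Theorems \ref{gen} and \ref{main}}
We describe each degeneracy by an equation $\mathcal F(\beta,x)=0$ of Fredholm index zero, in which $\omega$ is one of the unknowns $x$. We then apply Lemma \ref{trans}. Its hypothesis is that no nonzero functional annihilates all variations of $\mathcal F$. A dot now denotes the derivative in a direction $b\in C_0^\infty(0,\infty)$ of the variable $\beta$, with $\omega$ fixed. The functions $b$ and $Db$ are evaluated at $\phi^2$.

The maps below are built from compositions, products and inverses of isomorphisms in weighted Sobolev spaces of high order. So they are $C^1$ in $\beta\in C^k[0,M]$ for large $k$ and $M$. In particular, if $L_+$ has no radial kernel, it is an isomorphism between the radial spaces with weight $\gamma<\kappa_0$. Locally $\phi$ is then a $C^1$ function of $(\beta,\omega)$ in these spaces, and
\begin{equation}\label{dot}
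\dot\phi=L_+^{-1}(b\phi),\qquad\dot\cL=-Q_b+O(\phi|\dot\phi|).
\end{equation}
By separability, countably many such charts, sectors, weights and eigenvalue branches suffice. It is therefore enough to treat one map at a time.

We start with two lemmas, one for each end of the half line $r>0$.

\begin{lemma}\label{origin}
Let $\alpha\in\{0,1\}$. Let $\psi\ne0$ and $h$ be smooth radial functions with $L_+\psi=\alpha\phi$ and $L_+h=2\alpha\psi+f''(\phi)\psi^2$. Then $\int\big(b\phi h+(b+2Db)\psi^2\big)\ne0$ for some $b$.
\end{lemma}
\begin{proof}
We have $2Db=(\phi/\phi')\pd_r[b(\phi^2)]$. If the integral vanishes for all $b$, an integration by parts gives
$$h=r^{1-d}\big(r^{d-1}\psi^2/\phi'\big)'\qquad(r>0).$$
Since $\phi''(0)\ne0$, $d\ge3$ and $h$ is bounded, we get $\psi(0)=0$. If $\alpha=0$, this forces $\psi=0$. If $\alpha=1$, then $\psi\sim c_1r^2$ and $h\sim c_2r^2$ with $c_1c_2\ne0$. So $L_+h(0)\ne0$, contradicting the equation for $h$.
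\end{proof}

For $\chi\in C_0^\infty(\R)$ and large $R$, put $\chi_R(r)=\chi(r-R)$. Define $b=b_R$ by one of the rules
$$\text{(I)}\quad b(\phi^2)=\chi_R,\qquad\qquad\text{(II)}\quad b(\phi^2)\phi=L_+(\phi\chi_R).$$
In both cases $\|\dot\phi\|_{L^2}=\tO(e^{-\kappa_0R})$. In case (II), $\dot\phi=\phi\chi_R$ is localized near $R$.

We say that $w(r)$ has \emph{exponent} $\zeta\in\C$ if
$$w=r^\nu\big(\Re(ce^{\zeta r})+o(e^{r\Re\zeta})\big)$$
with $\nu\in\R$ and $c\ne0$, where $c$ is real if $\zeta$ is real. A nonzero real free solution has exponent $\kappa$ or $-\kappa$.

\begin{lemma}\label{far}
Each $(D^kb_R)(\phi^2)$ is supported in $R+\operatorname{supp}\chi$ and is bounded uniformly in $R$. Let $w$ have exponent $\zeta$, and let $\Pi$ be a real polynomial with $\Pi(\zeta/2\kappa_0)\ne0$. In case (II) assume also $\zeta\notin\{0,-2\kappa_0\}$. Then for a suitable $\chi$, along a sequence $R\to\infty$,
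$$\Big|\int(\Pi(D)b_R)\,w\Big|=e^{(\Re\zeta+o(1))R}.$$
\end{lemma}
\begin{proof}
By the Riccati equation for $\phi'/\phi$, all its derivatives tend to zero. So in the variable $t=r-R$, the operator $D=\frac\phi{2\phi'}\pd_r$ converges to $-\frac1{2\kappa_0}\pd_t$. Likewise $b_R(\phi^2)$ converges in $C_0^\infty$ to $\chi$ in case (I), and to $-\chi''+2\kappa_0\chi'$ in case (II). Choose $R$ with $ce^{\zeta R}$ real. Then $w(R+t)/w(R)\to\Re e^{\zeta t}$ locally uniformly. The integral divided by $R^{d-1}w(R)$ tends to
$$\Re\Big[\Pi(\zeta/2\kappa_0)\,\Pi_1(\zeta)\int\chi(t)e^{\zeta t}dt\Big],$$
where $\Pi_1=1$ in case (I) and $\Pi_1=-\zeta(\zeta+2\kappa_0)$ in case (II). This is nonzero for a suitable real $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
\emph{Step 1: (H3).} On radial functions consider
$$\mathcal F(\beta;\omega,\phi,\psi)=\big(-\Delta\phi+\omega\phi-f(\phi),\ L_+\psi,\ \|\psi\|_{L^2}^2-1\big),$$
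which has index zero. Let $(h,h_1,s)$ annihilate all variations at a zero where $\phi$ is a ground state. The variation in the direction $\psi$ of the unknown $\psi$ gives $s=0$. Then $L_+h_1=0$, so $h_1=c\psi$, because the radial kernel is one dimensional. Varying $\phi$ and $\beta$ gives
$$L_+h=cf''(\phi)\psi^2,\qquad\int\big(b\phi h+c(b+2Db)\psi^2\big)=0\quad\text{for all }b.$$
Lemma \ref{origin} with $\alpha=0$ gives $c=0$, and then $h=0$.

If $L_+$ has no radial kernel, let $\psi=L_+^{-1}\phi$ and $\mathcal F(\beta;\omega)=\la\psi,\phi\ra=-\frac12\frac d{d\omega}\|\phi_\omega\|_{L^2}^2$. By \eqref{dot},
$$\dot{\mathcal F}=\int\big(b\phi h+(b+2Db)\psi^2\big),\qquad h=L_+^{-1}(2\psi+f''(\phi)\psi^2).$$
This is nonzero for some $b$ by Lemma \ref{origin} with $\alpha=1$.

From now on we consider only ground states satisfying (H3)--(H4) and the properties obtained in the earlier steps.

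\emph{Step 2: (H5).} For $\xi\in X^2_\gamma$ let
$$\mathcal F(\beta;\omega,\tau,\xi)=\big(T_{\ell,\tau}\xi,\ \|\xi\|_{L^2}^2-1\big).$$
By Lemma \ref{ode}(a) its index is $-1+2-1=0$. As in Step 1, a nonzero annihilating functional has the form $(e,0)$, now with $e\in\mathcal E$. Varying $\tau$ gives $\la e,\sigma_3\xi\ra=0$, so $e\notin\R\xi$ by \eqref{krein}. By Lemma \ref{ode}(b),(c), $e=(h,0)+\text{fast}$ with $h\ne0$.

The product $h\xi_-$ has exponent $\zeta=\pm\kappa-\kappa'$. This number is nonreal if $\tau>\omega$. If $\tau\le\omega$, it lies in $(-2\kappa_0,0)$, since $0<\kappa'-\kappa\le\kappa'+\kappa<2\kappa_0$. Use rule (II). The functions $e-(h,0)$ and $\xi_+$ are exponentially smaller than the envelopes of $h$ and $\xi_-$ respectively, and $\phi\dot\phi=\phi^2\chi_R$. So for some $\delta>0$,
$$\la e,\dot T\xi\ra=-\int(Db)\,h\xi_-+O(e^{(\Re\zeta-\delta)R}).$$
By Lemma \ref{far} this is nonzero for some $R$, a contradiction.

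\emph{Step 3: (H6).} Let $\vartheta(r)$ be smooth, zero near $0$ and one near infinity. Consider $T_{\ell,\omega}$ on the space of functions $\xi=(c\vartheta r^{2-d-\ell},0)+w$, with $c\in\R$ and $w\in X^2_\gamma$. As a map into $X^0_\gamma$ it has index zero. Adding the unknown $\omega$ and the equation $c=1$ gives a map $\mathcal F$ of index zero. By (H5), every failure of (H6) is a zero of such a map.

At a zero, the kernel of $T_{\ell,\omega}$ is $\R\xi$. By Green's formula $\xi$ annihilates the range, so it spans the cokernel. It remains to check that $\la\xi,\dot T\xi\ra\neq0$ for some $b$. With rule (I),
$$\la\xi,\dot T\xi\ra=-\int(b+Db)\,r^{2(2-d-\ell)}+\tO(e^{-\kappa_0R}),$$
and Lemma \ref{far} applies with $\zeta=0$.

\emph{Step 4: (H7).} There are finitely many positive eigenvalues, by Lemma \ref{lap}. Each is simple in its sector and so is a $C^1$ function of $(\beta,\omega)$. Let $\lambda$ be one of them, with normalized eigenfunction $\xi$, tail $h=cK_{\ell,\kappa}\ne0$ and $\kappa=\sqrt{\omega-\lambda}$. With rule (II),
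\begin{equation}\label{dl}
\dot\lambda=\la\xi,\dot\cL\xi\ra=-\int(b+Db)\,h^2+\tO(e^{-(\kappa+\kappa_0)R}).
\end{equation}
Lemma \ref{far} applies to any $w$ with exponent $-2\kappa\in(-2\kappa_0,0)$.

Suppose first that two branches in different sectors coincide at a point, and let $h,\tilde h$ be the tails. We have
$$K_\nu(s)^2=\frac\pi{2s}e^{-2s}\Big(1+\frac{4\nu^2-1}{4s}+O(s^{-2})\Big).$$
The two values of $\nu$ differ, so the first two terms of $h^2-\tilde h^2$ cannot both cancel. Thus $h^2-\tilde h^2$ has exponent $-2\kappa$, and the difference of the branches has a nonzero variation.

Now let the $\lambda_j$ be distinct, and take $\mathcal F=n_0\omega+n\cdot\lambda$ with integer coefficients and $n\ne0$. By \eqref{dl}, the largest $\lambda_j$ with $n_j\ne0$ dominates $\dot{\mathcal F}$ exponentially. So $\dot{\mathcal F}\ne0$ for some $b$.

\emph{Step 5: (H8).} We prove more, namely that generically $\Gamma_m\ne0$ for all $m\in\bN\cup\bM$ with $|m|\ge2$. If this fails, choose a minimal $m$ with $\Gamma_m=0$. Then $c_a\ne0$ in \eqref{tails} for $0<a<m$. Let $\lambda_j$ be the smallest eigenvalue with $m_j>0$, and put
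$$m'=m-1_j,\qquad\kappa_*=\kappa_{m'}=\min_{a<m}\kappa_a.$$
Fix $\gamma$ with $\Re\kappa_m<\gamma<\kappa_*$. Near the given point, the $W_a$ with $a<m$ and $F_m$ are $C^1$ functions of $(\beta,\omega)$ with values in $X^k_\gamma$. The generator $e_m$ of the cokernel of the injective operator $T_m$ can be chosen $C^1$ in $X^2_{-\gamma}$. So $\mathcal F=\Gamma_m$ is $C^1$, and we must show that $\dot\Gamma_m\ne0$ for some $b$.

Since $\Gamma_m=0$, Lemma \ref{ode} gives a fast solution $W_m$ of $T_mW_m=F_m$. Differentiating $T_me_m=0$, we find
\begin{equation}\label{dG}
\dot\Gamma_m=\la e_m,\dot F_m-\dot T_mW_m\ra,\qquad\dot T_m=\dot\cL-(m\cdot\dot\lambda)\sigma_3.
\end{equation}
For $a\le m$, $|a|\geq2$, let $F^b_a$ be obtained from \eqref{rec} by replacing $\beta$ with $b$ and keeping the $W_{a'}$ fixed. Then
\begin{equation}\label{dF}
\dot F_a=F^b_a+\sum_{a'<a}C_{aa'}\dot W_{a'},
\end{equation}
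where the $C_{aa'}$ are bounded and $\tO(e^{-\kappa_*r})$. We use rule (I).

We first estimate the explicit terms $F_a^b$. Let $g(t)=\sqrt\omega-\sqrt{\omega-t}$ on $[0,\omega]$. This function is increasing and strictly convex, with $g(0)=0$, so it is strictly superadditive. By \eqref{tails}, for $0<a<m$,
$$\mathsf u_a:=U_a/\phi\ \text{ has exponent }g(a\cdot\lambda),\qquad\mathsf v_a:=V_a/\phi=\tO(1).$$
Write $U=\phi(1+\mathsf u)$ and $V=\phi(1+\mathsf v)$ in \eqref{rec}. Then $F^b_a/\phi$ is a linear combination, with constant coefficients, of the functions $D^kb$ times monomials in the $\mathsf u_{a'},\mathsf v_{a'}$. Each monomial has at least two factors, and its indices sum to $a$. Its growth rate is at most the sum of $g(a'\cdot\lambda)$ over its factors $\mathsf u_{a'}$. For $a<m$, superadditivity gives
\begin{equation}\label{Fb}
\|F^b_a\|_{L^2}=\tO(e^{-\kappa_aR}).
\end{equation}

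For $a=m$, this sum has the unique maximizer $\mathsf u_{1_j}\mathsf u_{m'}$. Indeed, replacing a factor $\mathsf v$ by $\mathsf u$ strictly increases it, and so does merging two out of three or more factors $\mathsf u$. For two factors, $t\mapsto g(t)+g(m\cdot\lambda-t)$ is strictly convex and symmetric on $[\lambda_j,m'\cdot\lambda]$. It is therefore maximal only at the endpoints, which by (H7) correspond only to the indices $1_j$ and $m'$.

The coefficient of $\mathsf u^2$ in $b(\phi^2(1+\mathsf u))(1+\mathsf u)$ is $\frac12D(D+1)b$. Write $e_m=(h,0)+\text{fast}$. The tail $h$ has exponent $+\kappa_m$: for $m\in\bM$ it is a nonzero oscillating free solution, and for $m\in\bN$ it grows because $m\cdot\lambda$ is not an eigenvalue. Thus for some $\delta>0$,
\begin{equation}\label{lead}
\la e_m,F^b_m\ra=c\int\big(D(D+1)b\big)\,w+O(e^{(\Re\zeta-\delta)R}),\qquad w=\frac{hU_{1_j}U_{m'}}\phi.
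\end{equation}
Here $c=\frac12$ if $m'=1_j$ and $c=1$ otherwise, and $w$ has exponent
$$\zeta=\kappa_m+\kappa_0-\kappa_{1_j}-\kappa_*.$$
If $m\in\bM$, then $\zeta$ is nonreal. If $m\in\bN$, then
$$\zeta=g(\lambda_j)+g(m'\cdot\lambda)-g(m\cdot\lambda)\in(-\kappa_0,0).$$
In both cases Lemma \ref{far} applies with $\Pi(s)=s(s+1)$. So \eqref{lead} has modulus $e^{(\Re\zeta+o(1))R}$ along a sequence.

It remains to bound the other terms of \eqref{dG}. For $a<m$, \eqref{dot} gives $\|\dot\cL W_a\|_{L^2}=\tO(e^{-\kappa_*R})$. By perturbation theory for simple eigenvalues, $|\dot\lambda_k|+\|\dot\xi_k\|_{L^2}=\tO(e^{-\kappa_*R})$ whenever $m_k>0$. For $a<m$ with $|a|\ge2$ we have $T_a\dot W_a=\dot F_a-\dot T_aW_a$, and $T_a^{-1}$ is bounded on $L^2$. So \eqref{dF}, \eqref{Fb} and induction give
$$\|\dot W_a\|_{L^2}=\tO(e^{-\kappa_*R})\qquad\text{for all }a<m.$$
Since $\Re\kappa_m<\kappa_*$, the products $C_{ma}^{\,t}e_m$ belong to $L^2$. Since $W_m$ is fast, we conclude that
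$$\dot\Gamma_m-\la e_m,F_m^b\ra=\tO(e^{-\kappa_*R})+\tO(e^{(\Re\kappa_m-\kappa_0)R}).$$
Now $\kappa_0>\kappa_{1_j}$ gives $\Re\zeta>\Re\kappa_m-\kappa_*$, so both errors are exponentially smaller than \eqref{lead}. Hence $\dot\Gamma_m\ne0$ for some $b$.

Lemma \ref{trans}, applied to the countably many maps of Steps 1--5, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a ground state which is not exceptional in Theorem \ref{gen}. If (H4) holds, Theorem \ref{cond} gives (ii).

Suppose that (H4) fails. The operator $L_+$ has a negative eigenvalue, since $\pd_1\phi$ lies in its kernel and changes sign. By (H3), either it has at least two, or $\la L_+^{-1}\phi,\phi\ra>0$. In both cases $\la L_+w,w\ra<0$ for some $w\perp\phi$. This is impossible for a local minimizer of the energy at fixed mass. By the Vakhitov--Kolokolov criterion \cite{Gr,CGNT}, the existence of such a $w$ implies that $H$ has a nonzero imaginary eigenvalue, which is (i).
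\end{proof}

\appendix
\section{Transversality}
The following is a form of the Sard--Smale argument \cite{Sm}, adapted to a Fr\'echet space of parameters.

\begin{lemma}\label{trans}
Let $X,Y$ be separable Banach spaces. Let $\mathcal F(\beta,x)\in Y$ be a $C^1$ map on an open subset of $\{\beta\in C^k[0,M]:\beta(0)=0\}\times X$. Let $\Sigma\subset(\beta_0+\cB)\times X$ be a set of zeros of $\mathcal F$. Assume that at each point of $\Sigma$, $\pd_x\mathcal F$ is Fredholm of index zero, and no nonzero element of $Y^*$ annihilates both its range and all the vectors $\pd_\beta\mathcal F\,b$, $b\in C_0^\infty(0,\infty)$. Then for generic $\beta$ the set $\{x:(\beta,x)\in\Sigma\}$ is countable.
\end{lemma}
\begin{proof}
Near a point of $\Sigma$, the Lyapunov--Schmidt reduction replaces $\mathcal F=0$ by a $C^1$ equation $g(\beta,s)=0$, with $s$ and $g$ in $\R^n$. By the density assumption on $\cB$, there is a finite dimensional subspace $B\subset\cB$ such that $dg$ is onto on $B\times\R^n$. This remains true on a neighborhood of $\mathcal U\times\mathcal V$, where $\mathcal U$ is a closed neighborhood in $\beta_0+\cB$ and $\mathcal V$ is a compact ball.

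Let $\mathcal C$ be the set of $\beta\in\mathcal U$ for which $g(\beta,\cdot)$ has a degenerate zero in $\mathcal V$. It is closed, by compactness of $\mathcal V$. Over each slice $\beta+B$, the set $\{g=0\}$ is a $C^1$ manifold of dimension $\dim B$, and the points of $\mathcal C$ are critical values of its projection to the slice. By Sard's theorem they form a null set in the slice. So $\mathcal C$ is nowhere dense. For $\beta\in\mathcal U\setminus\mathcal C$ there are finitely many zeros in $\mathcal V$. Countably many such neighborhoods cover $\Sigma$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} {\sc D. Bambusi}, {\em Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry}, Comm. Math. Phys. \textbf{320} (2013), 499--542.
\bibitem{BC} {\sc D. Bambusi, S. Cuccagna}, {\em On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. \textbf{133} (2011), 1421--1468.
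\bibitem{Be} {\sc M. Beceanu}, {\em New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. \textbf{159} (2011), 417--477.
\bibitem{BP} {\sc V.S. Buslaev, G.S. Perelman}, {\em On the stability of solitary waves for nonlinear Schr\"odinger equations}, Amer. Math. Soc. Transl. Ser. 2 \textbf{164} (1995), 75--98.
\bibitem{Ca} {\sc T. Cazenave}, {\em Semilinear Schr\"odinger equations}, Courant Lecture Notes \textbf{10}, 2003.
\bibitem{CGNT} {\sc S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai}, {\em Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007), 1070--1111.
\bibitem{Cu1} {\sc S. Cuccagna}, {\em The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states}, Comm. Math. Phys. \textbf{305} (2011), 279--331.
\bibitem{Cu2} {\sc S. Cuccagna}, {\em On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{366} (2014), 2827--2888.
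\bibitem{CM1} {\sc S. Cuccagna, M. Maeda}, {\em A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II}, arXiv:2009.00573.
\bibitem{CM2} {\sc S. Cuccagna, M. Maeda}, {\em Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method}, J. Evol. Equ. \textbf{22} (2022); arXiv:2111.02681.
\bibitem{CM3} {\sc S. Cuccagna, M. Maeda}, {\em The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$}, arXiv:2404.14287; see also arXiv:2405.11763.
\bibitem{CMi} {\sc S. Cuccagna, T. Mizumachi}, {\em On asymptotic stability in energy space of ground states for nonlinear Schr\"odinger equations}, Comm. Math. Phys. \textbf{284} (2008), 51--77.
\bibitem{CPV} {\sc S. Cuccagna, D. Pelinovsky, V. Vougalter}, {\em Spectra of positive and negative energies in the linearized NLS problem}, Comm. Pure Appl. Math. \textbf{58} (2005), 1--29.
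\bibitem{GO} {\sc V. Georgiev, M. Ohta}, {\em Nonlinear instability of linearly unstable standing waves for nonlinear Schr\"odinger equations}, J. Math. Soc. Japan \textbf{64} (2012), 533--548.
\bibitem{GNN} {\sc B. Gidas, W.-M. Ni, L. Nirenberg}, {\em Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. \textbf{7A} (1981), 369--402.
\bibitem{Gr} {\sc M. Grillakis}, {\em Linearized instability for nonlinear Schr\"odinger and Klein--Gordon equations}, Comm. Pure Appl. Math. \textbf{41} (1988), 747--774.
\bibitem{GSS} {\sc M. Grillakis, J. Shatah, W. Strauss}, {\em Stability theory of solitary waves in the presence of symmetry I, II}, J. Funct. Anal. \textbf{74} (1987), 160--197; \textbf{94} (1990), 308--348.
\bibitem{GNT} {\sc S. Gustafson, K. Nakanishi, T.-P. Tsai}, {\em Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves}, Int. Math. Res. Not. \textbf{66} (2004), 3559--3584.
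\bibitem{KT} {\sc M. Keel, T. Tao}, {\em Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.
\bibitem{Ki} {\sc T. Kim}, {\em Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations}, arXiv:2610.26111.
\bibitem{KKS} {\sc A.I. Komech, E.A. Kopylova, D. Stuart}, {\em On asymptotic stability of solitons for nonlinear Schr\"odinger equation}, arXiv:0807.1878.
\bibitem{Ma} {\sc Y. Martel}, {\em Asymptotic stability of small solitary waves for the one-dimensional cubic-quintic Schr\"odinger equation}, Invent. Math. \textbf{237} (2024).
\bibitem{Ri} {\sc G. Rialland}, {\em Asymptotic stability of solitons for near-cubic NLS equation with an internal mode}, arXiv:2404.13980.
\bibitem{Si} {\sc I.M. Sigal}, {\em Nonlinear wave and Schr\"odinger equations I}, Comm. Math. Phys. \textbf{153} (1993), 297--320.
\bibitem{Sm} {\sc S. Smale}, {\em An infinite dimensional version of Sard's theorem}, Amer. J. Math. \textbf{87} (1965), 861--866.
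\bibitem{SW} {\sc A. Soffer, M.I. Weinstein}, {\em Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. \textbf{136} (1999), 9--74.
\bibitem{W1} {\sc M.I. Weinstein}, {\em Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.
\bibitem{W2} {\sc M.I. Weinstein}, {\em Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. \textbf{39} (1986), 51--68.
\bibitem{GS} {\sc G. Zhou, I.M. Sigal}, {\em Relaxation of solitons in nonlinear Schr\"odinger equations with potential}, Adv. Math. \textbf{216} (2007), 443--490.
\end{thebibliography}
\end{document}
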